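\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Sc}{\mathbb S^1}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cX}{\mathcal X}
\title[Smooth singular curves of free boundary mean curvature flow]{Every smooth closed curve is the first singular set of a free boundary mean curvature flow}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
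\begin{abstract}
We show that every smooth closed embedded curve in Euclidean $\R^3$, and every nonempty closed subset of such a curve, is the first singular set of a mean-convex free boundary mean curvature flow in some smooth bounded domain. The construction works in all dimensions and gives flows in strictly convex domains with infinitely many singular times.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:introduction}
Let $\Omega\subset\R^{n+1}$ be a bounded domain with smooth boundary. A smooth family of compact hypersurfaces $M_t\subset\overline\Omega$ with $\partial M_t=M_t\cap\partial\Omega$ is a free boundary mean curvature flow if
\[
 (\partial_tx)^\perp=\vec H\quad\text{on }M_t,\qquad M_t\perp\partial\Omega\quad\text{along }\partial M_t.
\]
Stahl \cite{Stahl} proved that the flow from smooth initial data exists and is unique until its curvature blows up. The first singular set consists of the points near which the curvature is unbounded as this time is approached.

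For closed mean-convex hypersurfaces, White \cite{White2000} bounded the parabolic Hausdorff dimension of the singular set by $n-1$. Colding--Minicozzi \cite{CM2016} proved that this set is rectifiable, and Sun--Wang--Xue \cite{SWX} placed its degenerate cylindrical part locally in $C^{2,\alpha}$ submanifolds. By Daniels-Holgate--Hershkovits--Sz\'ekelyhidi \cite{DHS}, it is finite for generic initial data. Edelen--Haslhofer--Ivaki--Zhu \cite{EHIZ} extended White's theory, including the dimension bound, to free boundary flows in arbitrary smooth domains. Bao--Haslhofer \cite{BaoHaslhofer} recently obtained canonical neighborhoods for the cylindrical and half-cylindrical singularities of free boundary flows.

Much less is known about which sets occur. White \cite[Sec.~5]{White2002} conjectured that a singular set in $\R^3$ consists of isolated points and curves. In the other direction, Colding--Minicozzi conjectured that every smooth curve in $\R^3$ is the singular set of a mean-convex flow; see \cite{SXII}, and the related Problem~5.6 of Haslhofer \cite{Haslhofer}. Jingwen Chen \cite{Chen2026} realized every nonempty finite set as the first singular set of a mean-convex torus. The singular curves in the Euclidean examples known to us are all orbits of rigid motions. These include the circle of the marriage ring, the circles of Chen--Lee--Sun--Zhao \cite{CLSZ}, and the lines of the incomplete flows of Huang--Zhao \cite{HuangZhao}. If the ambient metric may be perturbed, Tsiamis \cite{Tsiamis} realizes arbitrary closed subsets of a linear subspace of codimension at least two, as Simon \cite{Simon} did in higher codimension for the singular sets of stable minimal hypersurfaces.

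We keep the Euclidean metric and prove the free boundary version of the Colding--Minicozzi conjecture. The same theorem shows that the free boundary version of White's conjecture is false.

\begin{theorem}\label{thm:main}
Let $\Gamma\subset\R^3$ be a smooth closed embedded curve, and let $K\subset\Gamma$ be nonempty and closed. For every sufficiently small $T>0$ there are a smooth bounded domain $\Omega\subset\R^3$ with $\Gamma\subset\partial\Omega$ and a smooth embedded strictly mean-convex annulus $M_0\subset\overline\Omega$ whose free boundary mean curvature flow has first singular time $T$ and first singular set $K$.
\end{theorem}

Thus $K$ may be any smooth knot, an arc, a convergent sequence or a Cantor set of positive length. When $K=\Gamma$, the whole annulus collapses onto $\Gamma$. Theorem~\ref{thm:main} is a special case of the next statement, in which the domain is prescribed up to a small perturbation.

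\begin{theorem}\label{thm:general}
Let $n\geq2$, let $\Omega_0\subset\R^{n+1}$ be a smooth bounded domain, and let $\Gamma$ be a smooth closed embedded two-sided hypersurface of $\partial\Omega_0$. Let $K\subset\Gamma$ be nonempty and closed. For every sufficiently small $T>0$ there are a function $\sigma\in C^\infty(\partial\Omega_0)$ and a free boundary mean curvature flow $\{M_t\}_{0\leq t<T}$, in the domain $\Omega$ bounded by the normal graph of $\sigma$, with the following properties.
\begin{enumerate}
\item[(i)] The function $\sigma$ vanishes to infinite order on $\Gamma$ and is supported within distance $3\sqrt T$ of $\Gamma$. For all $k$ and $N$ it satisfies $\|\sigma\|_{C^k}\leq C_{k,N}T^N$.
\item[(ii)] Each $M_t$ is embedded, strictly mean-convex and diffeomorphic to $\Gamma\times[0,1]$.
\item[(iii)] The first singular time is $T$, and the first singular set is $K$.
\item[(iv)] The curvature satisfies $|A|\leq C(T-t)^{-1/2}$. At each point of $K$ the tangent flow is half of the shrinking cylinder $\R^{n-1}\times\Sc$, with multiplicity one.
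\end{enumerate}
\end{theorem}

By (i), the domain $\Omega$ is strictly convex or strictly mean-convex whenever $\Omega_0$ is and $T$ is small. Continuing the flow past $T$ gives the following.

\begin{corollary}\label{cor:times}
For every $n\geq2$ there are strictly convex domains in $\R^{n+1}$, arbitrarily $C^\infty$-close to the unit ball, that contain a smooth connected strictly mean-convex free boundary hypersurface whose level set flow has infinitely many singular times.
\end{corollary}

\begin{remark}
Our singular points lie on $\partial\Omega$, and $\Omega$ depends on $\Gamma$, $K$ and $T$. The proof uses the boundary in an essential way. It does not decide whether a closed surface in $\R^3$ can collapse onto a curve other than a round circle.
\end{remark}

As far as we know, these are the first mean curvature flows of surfaces in flat $\R^3$ with a singular curve that has no continuous symmetry, or with a Cantor set of singularities. When the metric is allowed to vary, the error of an approximate solution can be absorbed in the metric at the point where it arises. Here the equation is fixed at every point. An error depending on $n+1$ variables has to be removed by choosing a function $\sigma$ of $n$ variables, although the shrinking cylinder is unstable along all of $\Gamma$.

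Blow-up sets have been prescribed for nonlinear wave equations by Kichenassamy--Littman \cite{KL} and Cazenave--Martel--Zhao \cite{CMZ}. From these works we take the use of a logarithmic expansion, and of a local blow-up time that is flat on the prescribed set. A wave equation can be solved backward from the singular time, which is not possible for our equation. We use feedback stabilization instead. The use of finitely many modes for this purpose goes back at least to Triggiani \cite{Triggiani}. Increasing the number of controlled modes as the final time approaches is the idea of Lebeau--Robbiano \cite{LR}, and it appears in feedback form in the work of Coron--Nguyen \cite{CoronNguyen} and Xiang \cite{Xiang}. Xiang also uses a Lyapunov function that weights low and high modes differently.

\subsection*{Outline of the proof}
We shift time so that the singular time is $0$. Choose a function $W\geq0$ on $\Gamma$ that vanishes exactly on $K$, to infinite order. The flow will be close to the half of the tube of radius $r=\sqrt{2(W-t)}$ about $\Gamma$ that lies in $\Omega_0$. In Section~\ref{sec:formal} we correct this half-tube so that it meets $\partial\Omega_0$ orthogonally and solves the equation up to an error smaller than every power of $r$.

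We then complete the half-tube to a closed tube. A force acting on a sector of this tube that lies well outside $\Omega_0$ does not change the equation inside $\Omega_0$. In Section~\ref{sec:estimates} we choose such a force to damp the low Fourier modes on each cross-section, with more modes damped as $r$ decreases. This gives an exact mean curvature flow on somewhat more than half of the tube, which agrees with the approximate solution to infinite order in $r$.

The exact flow misses the boundary condition on $\partial\Omega_0$ by an error of the same infinite order. However, a flow meets orthogonally any hypersurface made up of its normal trajectories. In Section~\ref{sec:selection} we select the trajectories that lie on $\partial\Omega_0$ at time $0$, and show that they sweep out part of the boundary of a smooth domain.

\section{Preliminaries}\label{sec:preliminaries}
Fix $\Omega_0$, $\Gamma$ and $K$ as in Theorem~\ref{thm:general}. Let $\mathbf n$ be the inward unit normal of $\partial\Omega_0$, and let $\mathbf e$ be a unit normal field of $\Gamma$ in $\partial\Omega_0$. For $z\in\Gamma$ and small $y=(y_1,y_2)$, we assign the coordinates $(z,y)$ to the point $x'+y_2\mathbf n(x')$, where $x'=\exp^{\partial\Omega_0}_z(y_1\mathbf e)$. In these coordinates $\Omega_0=\{y_2>0\}$. The Euclidean metric $g$ agrees with the product metric $g_0=g_\Gamma+|dy|^2$ at $y=0$, and the $g$-gradient of $y_2$ is $\partial_{y_2}$ everywhere. Write $y=\rho(\cos\theta,\sin\theta)$ with $\theta\in\Sc=\R/2\pi\mathbb Z$. The symbols $\nabla$ and $\Delta$ always refer to $\Gamma$.

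\begin{lemma}\label{lem:graph}
Let $R=e^{u(z,\theta,t)}$ be small, and put
\[
 p=(R\nabla u,u_\theta),\qquad
 P=\begin{pmatrix}R^2\nabla^2u&R\nabla u_\theta\\ R\nabla u_\theta&u_{\theta\theta}\end{pmatrix}.
\]
The hypersurfaces $\{\rho=R\}$ move by mean curvature if and only if
\begin{equation}\label{eq:graph}
 R^2u_t=\alpha(z,\theta,R,p)\cdot P+\beta(z,\theta,R,p).
\end{equation}
The coefficients $\alpha$ and $\beta$ are smooth up to $R=0$, where
\begin{equation}\label{eq:flat}
 \alpha=I-\frac{p\otimes p}{1+|p|^2},\qquad \beta=-\frac{1+p_\theta^2}{1+|p|^2}.
\end{equation}
\end{lemma}
\begin{proof}
Put $F=\log\rho-u$. The zero set of $F$ moves by mean curvature if and only if $F_t=-u_t$ equals the trace of $\operatorname{Hess}_gF$ over its tangent space. Use the coframe formed by $e^\rho=d\rho$, an orthonormal coframe of $\Gamma$, and $e^\theta=\rho\,d\theta$. On the zero set, $R\,dF$ has components $(1,-p)$, and
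\[
 R^2\operatorname{Hess}_{g_0}F=e^\theta\otimes e^\theta-e^\rho\otimes e^\rho
 +p_\theta(e^\rho\otimes e^\theta+e^\theta\otimes e^\rho)-P.
\]
Taking the $g_0$-trace over the orthogonal complement of $(1,-p)$ gives \eqref{eq:graph} with the coefficients \eqref{eq:flat}. In this coframe the components of $g$, and of the difference between the connections of $g$ and $g_0$, are smooth functions of $(z,\theta,\rho)$ up to $\rho=0$. The difference of the connections changes $R^2\operatorname{Hess}F$ by $R$ times a smooth function of $(z,\theta,R,p)$. Since $g=g_0$ at $\rho=0$, the lemma follows.
\end{proof}

We extend $\alpha$ and $\beta$ smoothly to all real $R$. The extension plays no role for the solutions that we construct.

If $K=\Gamma$, put $W=0$. Otherwise let $\delta$ be the regularized distance from $K$ of Stein \cite[Ch.~VI, \S2]{Stein}. It is smooth off $K$, is comparable to the distance from $K$, and satisfies $|\nabla^j\delta|\leq C_j\delta^{1-j}$. Put $W=Te^{-1/\delta}$ on $\Gamma\setminus K$ and $W=0$ on $K$. In both cases $W$ is smooth, its zero set is $K$, and for $T\leq1$,
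\begin{equation}\label{eq:W}
 0\leq W\leq T,\qquad |\nabla^jW|\leq C_{j,\varepsilon}W^{1-\varepsilon}
 \quad(j\geq0,\ 0<\varepsilon<1).
\end{equation}
Here and below all constants are independent of $T$. We work on the time interval $[-T,0]$ and set
\[
 r=\sqrt{2(W(z)-t)},\qquad \tau=-\log r,\qquad
 \cX=(\Gamma\times[-T,0])\setminus(K\times\{0\}).
\]
On $\cX$ we have $r>0$, $2|t|\leq r^2\leq4T$ and $r^2\partial_t\tau=1$.

A smooth function or tensor field $f$ on $\cX\times\Sc$, given for each small $T$, belongs to $\cO^d$ if
\begin{equation}\label{eq:symbols}
 |\nabla^a\partial_\theta^b\partial_t^cf|\leq C_{a,b,c,\varepsilon}\,r^{d-2c-\varepsilon}
 \qquad\text{for all }a,b,c\geq0\text{ and }\varepsilon>0.
\end{equation}
We use the same notation when $\theta$ ranges over a compact interval or is absent, and we put $\cO^\infty=\bigcap_d\cO^d$. Orders add under multiplication. By \eqref{eq:W}, $r^j\in\cO^j$ for all integers $j$, $\tau\in\cO^0$, and
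\[
 \xi:=r\nabla\log r=\frac{\nabla W}r\in\cO^1,\qquad
 \Xi:=r^2\nabla^2\log r=\nabla^2W-2\xi\otimes\xi\in\cO^2.
\]
In particular $|\nabla r|=|\xi|\leq Cr^{1/2}$. For small $T$, each point of $\cX$ therefore lies in the product of a ball of radius $r$ and a time interval of length $r^2/8$, contained in $\cX$, on which $r$ stays within a factor two of its value at that point. Interpolation on these sets gives the following criterion.
\begin{equation}\label{eq:criterion}
\begin{minipage}{0.85\textwidth}
If $|f|\leq C_Nr^N$ for all $N$, and each derivative of $f$ is bounded by a constant times some power of $1/r$, then $f\in\cO^\infty$.
\end{minipage}
\end{equation}

Let $D^kv$ denote the collection of scaled derivatives $r^a\nabla^a\partial_\theta^bv$ with $a+b=k$. If $R=re^v$, then $R\nabla u=e^v(\xi+r\nabla v)$ and $R^2\nabla^2u=e^{2v}(\Xi+r^2\nabla^2v)$. Equation \eqref{eq:graph} becomes $r^2v_t=1+e^{-2v}(\alpha\cdot P+\beta)$, which we write as
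\begin{equation}\label{eq:P}
 \cP(v):=r^2v_t-v_{\theta\theta}-r^2\Delta v-2v-\cQ(v)=0.
\end{equation}
Here $\cQ(v)$ is a smooth function of $(z,\theta)$ and $(r,\xi,\Xi,v,Dv,D^2v)$ that is affine in $D^2v$. By \eqref{eq:flat}, its restriction to $(r,\xi,\Xi)=0$ vanishes to second order at $(v,Dv,D^2v)=0$.

For Corollary~\ref{cor:times} we need the free boundary level set flow $U_t\subset\overline\Omega$ of a compact region whose relative boundary is a smooth strictly mean-convex free boundary hypersurface; see \cite{GigaSato,EHIZ}. Its spacetime track is closed, and it agrees with the smooth flow as long as the latter exists. If a closed round ball lies in $U_t\cap\Omega$, its evolution by mean curvature stays inside the flow. Finally, for $t'>t$ the set $U_{t'}$ lies in the interior of $U_t$ relative to $\overline\Omega$.

\section{The approximate solution}\label{sec:formal}
The part of the tube that lies in $\overline\Omega_0$ corresponds to $0\leq\theta\leq\pi$. We fix the slightly larger arc $J=[-\frac14,\pi+\frac14]\subset\Sc$.

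\begin{proposition}\label{prop:formal}
There are $V\in\cO^1$ and $E\in\cO^\infty$ on $\cX\times\Sc$ such that $V_\theta=0$ at $\theta=0,\pi$, and $\cP(V)=E$ for $\theta\in J$.
\end{proposition}
\begin{proof}
We first let $\theta$ range over $[-1,\pi+1]$. Fix finitely many vector fields that span $T\Gamma$. By a derivative of $W$ we mean the result of applying one or more of these fields to $W$. Let $\cA^d$ be the space of finite sums of terms
\begin{equation}\label{eq:term}
 r^j\,G(z)\,h(z,\theta,\tau),\qquad j\in\mathbb Z,\quad j+2q\geq d,
\end{equation}
where $G$ is a product of $q\geq0$ derivatives of $W$, and $h$ is a polynomial in $\tau$ with coefficients that are smooth in $(z,\theta)$ and independent of $T$. Then $\cA^d\subset\cO^d$ by \eqref{eq:W}, and $\cA^d\cA^{d'}\subset\cA^{d+d'}$. For each of the chosen fields $X$ we have $Xr^j=jr^{j-2}XW$ and $X\tau=-r^{-2}XW$. Hence $X$ and $\partial_\theta$ preserve $\cA^d$, and so does $r^2\partial_t$. The components of $r$, $\xi$ and $\Xi$ lie in $\cA^1$.

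Put $\widehat\cA^d=\bigcap_N(\cA^d+\cO^N)$. Consider a smooth function of $(z,\theta)$ and of finitely many further variables, and suppose that it vanishes when the further variables do. If we substitute elements of $\cA^1$ for them, the result lies in $\widehat\cA^1$ by Taylor's formula. This applies to $\cQ$ and to its first derivatives with respect to $(v,Dv,D^2v)$. Writing $L=r^2\partial_t-\partial_\theta^2-2$, we obtain
\begin{equation}\label{eq:induction}
 \cP(0)\in\widehat\cA^1,\qquad
 \cP(v+f)-\cP(v)-Lf\in\widehat\cA^{d+1}\quad\text{for }v\in\cA^1,\ f\in\cA^d,\ d\geq1.
\end{equation}
For the second statement we have also used $r^2\Delta f\in\cA^{d+2}$.

Next we show that every element of $\cA^d$ equals $Lf$ for some $f\in\cA^d$ with $f_\theta=0$ at $\theta=0,\pi$. It suffices to treat one term \eqref{eq:term}. For $f=r^jG\,k(z,\theta,\tau)$ the equation reads
\[
 (\partial_\tau+L_j)k=h,\qquad L_j=-\partial_\theta^2-j-2.
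\]
On $[0,\pi]$ with Neumann conditions, $L_j$ is self-adjoint with kernel of dimension at most one. Split $h=h^0+h^\perp$ into its components in the kernel and in the orthogonal complement. A solution is
\[
 k=\int_0^\tau h^0\dd\tau'+\sum_{i\geq0}(-1)^iL_j^{-i-1}\partial_\tau^ih^\perp.
\]
The sum is finite, so $k$ is a polynomial in $\tau$ with smooth coefficients. These coefficients solve an inhomogeneous linear system of ordinary differential equations in $\theta$, and therefore extend as solutions to $[-1,\pi+1]$.

By induction, \eqref{eq:induction} now gives $V_d\in\cA^d$, $d\geq1$, satisfying the Neumann conditions and
\[
 \cP(V_1+\dots+V_{N-1})\in\widehat\cA^N\subset\cO^N\qquad\text{for all }N\geq1.
\]
Let $\chi$ be a smooth function on $[0,\infty)$ that equals one near $0$ and vanishes on $[1,\infty)$. The functions $\chi(r/\varepsilon)$ satisfy the estimates \eqref{eq:symbols} of order zero uniformly in $\varepsilon>0$. We can thus choose $\varepsilon_d\downarrow0$, independently of $T$, so that for $d\geq2$,
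\[
 r^{2c}\bigl|\nabla^a\partial_\theta^b\partial_t^c\bigl(\chi(r/\varepsilon_d)V_d\bigr)\bigr|\leq2^{-d}r^{d-1}
 \qquad\text{whenever }a+b+c\leq d.
\]
The sum $V=\sum_{d\geq1}\chi(r/\varepsilon_d)V_d$ satisfies the Neumann conditions, and $V-\sum_{d<N}V_d\in\cO^N$ for every $N$. Hence $V\in\cO^1$ and $\cP(V)\in\cO^\infty$.

Finally, multiply $V$ by a function of $\theta$ that equals one on $[-\frac12,\pi+\frac12]$ and is supported in $(-1,\pi+1)$. This defines $V$ on the whole circle. Let $E$ be the product of $\cP(V)$ with a function of $\theta$ that equals one on $J$ and is supported in $(-\frac12,\pi+\frac12)$.
\end{proof}

\section{Weighted estimates and stabilization}\label{sec:estimates}
In this section we remove the error $E$ over the arc $J$.

\begin{proposition}\label{prop:exact}
For all sufficiently small $T$ there is $w\in\cO^\infty$ on $\cX\times\Sc$ such that $\cP(V+w)=0$ for $\theta\in J$.
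\end{proposition}

The operator $L$ annihilates $r^{j^2-2}\cos j\theta$ and $r^{j^2-2}\sin j\theta$. For $j\leq1$ these solutions grow as $r\to0$, and for no $j$ do they lie in $\cO^\infty$. Thus every Fourier mode must eventually be controlled.

\subsection{The feedback and the energy estimate}
Let $e_0,e_1,\ldots$ be the real orthonormal Fourier basis of $L^2(\Sc)$, ordered so that $-e_m''=\mu_me_m$ with $\mu_m=\lceil m/2\rceil^2$. We write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the inner product and norm of $L^2(\Sc)$, and $w_m(z,t)=\langle w(z,\cdot,t),e_m\rangle$.

A nonzero trigonometric polynomial cannot vanish on an arc. Hence for each $m$ there is a function
\[
 \psi_m\in C_c^\infty(\Sc\setminus J)\quad\text{with}\quad
 \langle\psi_m,e_l\rangle=\delta_{lm}\quad\text{for }0\leq l\leq m.
\]
Fix an increasing sequence $\tau_m$ such that
\begin{equation}\label{eq:taum}
 \tau_m\geq e^{m+1}+1,\qquad
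 \tau_m\geq\sum_{l\leq m}\bigl(\|\psi_l\|^2+\|\psi_l\|_{C^m}\bigr).
\end{equation}
Let $\zeta$ be smooth and nondecreasing, with $\zeta=0$ on $(-\infty,0]$ and $\zeta=1$ on $[1,\infty)$. Put $\zeta_m=\zeta(\tau-\tau_m)$, and define the feedback
\[
 \cB w=\tau\sum_{m\geq0}\zeta_m\,w_m\,\psi_m(\theta).
\]
The sum is locally finite on $\cX$, and $\cB w=0$ for $\theta\in J$. We take $T$ so small that $\tau\geq3$ and $|\xi|\leq1$ on $\cX$. The second condition in \eqref{eq:taum} gives $\sum_{\tau_m\leq\tau}\|\psi_m\|_{C^k}\leq C_k\tau$. Consequently, at each $(z,t)$,
\begin{equation}\label{eq:B-bound}
 |D^k\cB w|\leq C_k\tau^2\sum_{j\leq k}\sup_\theta|D^jw|.
\end{equation}

We shall solve, on the closed manifold $\Gamma\times\Sc$, the initial value problem
\begin{equation}\label{eq:w}
\begin{aligned}
 r^2w_t&=w_{\theta\theta}+r^2\Delta w+2w+\cQ(V+w)-\cQ(V)-E-\cB w,\\
 w(\cdot,-T)&=0.
\end{aligned}
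\end{equation}
The equation says that $\cP(V+w)=\cP(V)-E-\cB w$, and the right-hand side vanishes for $\theta\in J$.

The feedback damps the mode $m$ and, in doing so, excites only modes of higher index. We use this triangular structure by giving the higher modes smaller weights. Put
\[
 a_m(\tau)=\tau^{-2\sum_{l<m}\zeta(\tau-\tau_l+1)},\qquad
 \langle f,g\rangle_a=\sum_ma_mf_mg_m,\qquad |f|_a^2=\langle f,f\rangle_a.
\]
The weights are nonincreasing both in $m$ and in $\tau$. By \eqref{eq:taum}, at most $\log\tau$ terms in the exponent are nonzero. Therefore
\begin{equation}\label{eq:weights}
 e^{-2(\log\tau)^2}\leq a_m\leq1,\qquad |a_m'|\leq C\tau a_m,\qquad
 a_{m+1}=\tau^{-2}a_m\ \text{ when }\zeta_m\neq0.
\end{equation}
Note that $e^{2(\log\tau)^2}$ grows more slowly than every positive power of $1/r=e^\tau$. This is what allows us to treat $\cQ$ as a perturbation.

\begin{lemma}\label{lem:feedback}
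At each point of $\cX$,
\[
 -2\langle w,\cB w\rangle_a\leq-\tau\sum_m\zeta_ma_mw_m^2+|w|_a^2.
\]
\end{lemma}
\begin{proof}
We have $\langle w,\psi_m\rangle_a=a_mw_m+\sum_{l>m}a_lw_l\langle\psi_m,e_l\rangle$. If $\zeta_m\neq0$, the Cauchy--Schwarz inequality and \eqref{eq:weights} bound the absolute value of the last sum by
\[
 a_{m+1}^{1/2}\|\psi_m\|\,|w|_a=\tau^{-1}a_m^{1/2}\|\psi_m\|\,|w|_a.
\]
For such $m$ it follows that
\[
 -2\tau w_m\langle w,\psi_m\rangle_a
 \leq-2\tau a_mw_m^2+2a_m^{1/2}|w_m|\,\|\psi_m\|\,|w|_a
 \leq-\tau a_mw_m^2+\tau^{-1}\|\psi_m\|^2|w|_a^2.
\]
Multiply by $\zeta_m$ and sum over $m$. The lemma follows because $\sum_m\zeta_m\|\psi_m\|^2\leq\tau$ by \eqref{eq:taum}.
\end{proof}

\begin{lemma}\label{lem:energy}
For all sufficiently small $T$ the following holds. Let $w$ be a smooth solution of \eqref{eq:w} on $[-T,t_1]$, where $t_1<0$, and suppose that
\begin{equation}\label{eq:bootstrap}
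 |w|+|Dw|+|D^2w|\leq r.
\end{equation}
Then for every $N\geq1$ there is a constant $C_N$, independent of $T$ and $t_1$, such that
\begin{equation}\label{eq:L2}
 \int_\Gamma r^{-N}\|w\|^2\dd z\leq C_N\qquad\text{for }-T\leq t\leq t_1.
\end{equation}
\end{lemma}
\begin{proof}
Put $\lambda(\tau)=\min_m(\mu_m+\tau\zeta_m)$. This function is continuous, and $\lambda\leq\tau$ since $\mu_0=0$. It tends to infinity, because $\mu_m\to\infty$ and each $\zeta_m$ is eventually one. Take $T$ so small that $\lambda\geq7$ on $\cX$. Given $N$, define $h(\tau)$ by
\[
 h(3)=0,\qquad h'=\min\{N,(\lambda-7)/2\}.
\]
Then $|h-N\tau|\leq C_N$. On $\cX$ we have $0\leq h'\leq\tau$, whatever the value of $N$. Consider the energy
\[
 \mathcal E(t)=\int_\Gamma e^{2h}|w|_a^2\dd z.
\]
Since $r^2\partial_t\tau=1$ and $a_m'\leq0$,
\begin{equation}\label{eq:energy-derivative}
 \mathcal E'\leq\int_\Gamma r^{-2}e^{2h}\bigl(2h'|w|_a^2+2\langle w,r^2w_t\rangle_a\bigr)\dd z.
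\end{equation}

We insert \eqref{eq:w}. The quantities $r$, $\xi$, $\Xi$ and $V$ lie in $\cO^1$, and $\cQ$ is affine in the second derivatives. Thus \eqref{eq:bootstrap} and the vanishing properties of $\cQ$ give
\begin{equation}\label{eq:q}
\begin{gathered}
 \cQ(V+w)-\cQ(V)=q_2\cdot D^2w+q_1\cdot Dw+q_0w,\\
 |q_0|+|q_1|+|q_2|+|Dq_2|\leq Cr^{1/2}.
\end{gathered}
\end{equation}
Here $q_2$ is the coefficient of the second derivatives in $\cQ$, evaluated at $V+w$, and it does not involve $D^2w$.

Write $\langle w,f\rangle_a=\langle\widetilde w,f\rangle$ with $\widetilde w=\sum_ma_mw_me_m$. Since $r|\nabla\tau|=|\xi|\leq1$, \eqref{eq:weights} gives $\|\widetilde w\|+\|D\widetilde w\|\leq C\tau(\|w\|+\|Dw\|)$. Integrate by parts once on $\Gamma\times\Sc$ in the term containing $q_2$. A scaled derivative that falls on $e^{2h}$ or on a power of $r$ costs a factor at most $C\tau$. Hence the contribution of \eqref{eq:q} to \eqref{eq:energy-derivative} is at most
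\begin{equation}\label{eq:error}
 C\int_\Gamma r^{-2}e^{2h}\,\tau r^{1/2}\bigl(\|w\|^2+\|Dw\|^2\bigr)\dd z.
\end{equation}
The term $r^2\Delta w$ contributes
\[
 -2\int_\Gamma e^{2h}\sum_m\bigl(a_m|\nabla w_m|^2+(2h'a_m+a_m')\,w_m\nabla\tau\cdot\nabla w_m\bigr)\dd z.
\]
Since $r|\nabla\tau|\leq Cr^{1/2}$, the part containing $\nabla\tau$ is also bounded by \eqref{eq:error}. The constants in these bounds do not depend on $N$. By \eqref{eq:weights},
\[
 \|w\|^2+\|Dw\|^2\leq e^{2(\log\tau)^2}\sum_ma_m\bigl((1+\mu_m)w_m^2+r^2|\nabla w_m|^2\bigr),
\]
and $\tau e^{-\tau/2}e^{2(\log\tau)^2}\to0$ as $\tau\to\infty$. If $T$ is small, independently of $N$, the two errors together are therefore at most
\[
 \int_\Gamma r^{-2}e^{2h}\sum_ma_m\bigl((1+\mu_m)w_m^2+r^2|\nabla w_m|^2\bigr)\dd z.
\]

For the remaining terms we use Lemma~\ref{lem:feedback} together with
\[
 2\langle w,w_{\theta\theta}+2w\rangle_a=\sum_m(4-2\mu_m)a_mw_m^2,\qquad
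 -2\langle w,E\rangle_a\leq|w|_a^2+\|E\|^2.
\]
Adding all contributions gives
\[
 \mathcal E'\leq\int_\Gamma r^{-2}e^{2h}\Bigl(\sum_m(2h'+7-\mu_m-\tau\zeta_m)a_mw_m^2+\|E\|^2\Bigr)\dd z.
\]
Each coefficient in the sum is nonpositive by the choice of $h$. Since $E\in\cO^\infty$, we get $\mathcal E'\leq C_N$, and hence $\mathcal E\leq C_N$. Finally, $e^{2h}a_m\geq c_Nr^{-2N}e^{-2(\log\tau)^2}\geq c_N'r^{-N}$, which proves \eqref{eq:L2}.
\end{proof}

\subsection{Pointwise estimates and continuation}
\begin{lemma}\label{lem:pointwise}
Under the hypotheses of Lemma~\ref{lem:energy}, $|D^kw|\leq C_{k,N}r^N$ for all $k$ and $N$, with constants independent of $T$ and $t_1$.
\end{lemma}
\begin{proof}
Fix $(z_0,t_0)$ with $t_0\leq t_1$, and put $r_0=r(z_0,t_0)$. On
\[
 B_{r_0}(z_0)\times\Sc\times[\max\{-T,t_0-r_0^2\},t_0]
\]
we have $r_0/2\leq r\leq2r_0$. Measure distances on $\Gamma$ in units of $r_0$ and time in units of $r_0^2$. In the resulting spatial coordinates $x$, equation \eqref{eq:w} has the form
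\begin{equation}\label{eq:local}
 w_t=\gamma^{ij}(x,t,w,\partial w)\,\partial_{ij}w+b(x,t,w,\partial w)-(r_0/r)^2\cB w.
\end{equation}
It is uniformly parabolic by \eqref{eq:q}, and all derivatives of the functions $\gamma^{ij}$ and $b$ are uniformly bounded on the relevant range of their arguments. By \eqref{eq:B-bound} and \eqref{eq:bootstrap}, both $w_t$ and $\partial^2w$ are bounded. Hence $\partial w$ and the coefficients $\gamma^{ij}$ are uniformly H\"older continuous in $(x,t)$.

Suppose that $k\geq2$ and that $|D^jw|\leq C_kr$ everywhere for $j\leq k$. For $k=2$ this is \eqref{eq:bootstrap}. Since $\tau^2r$ is bounded, \eqref{eq:B-bound} shows that the last term of \eqref{eq:local} has bounded spatial derivatives up to order $k$. We apply the interior $W^{2,1}_p$ estimates \cite[Ch.~VII]{Lieberman}, which hold up to $t=-T$ because the initial data vanish. Differentiating \eqref{eq:local} $k-1$ times gives an equation with bounded right-hand side, so $\partial^{k+1}w$ is locally bounded in $L^p$ for every $p<\infty$. After $k$ differentiations the right-hand side is bounded by $C(1+|\partial^{k+1}w|)$. Thus $\partial^kw$ is locally bounded in $W^{2,1}_p$. For large $p$ this bounds $w(\cdot,t_0)$ in $C^{k+1,1/2}$ on the product of a smaller ball with $\Sc$.

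By \eqref{eq:L2}, the $L^2$ norm of $w(\cdot,t_0)$ on this rescaled set is at most $C_Nr_0^N$ for every $N$. Interpolation gives $|D^jw|\leq C_{k,N}r^N$ at $(z_0,t_0)$ for $j\leq k+1$ and all $N$. The lemma follows by induction on $k$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:exact}]
On a compact subinterval of $[-T,0)$, the function $r$ is bounded below and only finitely many terms of $\cB$ are nonzero. There $\cB$ is a bounded operator on every parabolic H\"older space. The usual contraction argument for quasilinear parabolic equations on a closed manifold therefore applies to \eqref{eq:w}. It gives a smooth solution for a short time, which can be continued as long as the equation is uniformly parabolic and the derivatives of the solution stay bounded.

Condition \eqref{eq:bootstrap} holds strictly at $t=-T$. As long as it holds, Lemma~\ref{lem:pointwise} bounds all derivatives and gives $|w|+|Dw|+|D^2w|\leq Cr^2$. For small $T$ the last quantity is at most $r/2$. The solution thus exists and satisfies \eqref{eq:bootstrap} on all of $[-T,0)$. Lemma~\ref{lem:pointwise} bounds its spatial derivatives by every power of $r$, and differentiating \eqref{eq:w} gives the same bounds for derivatives involving $t$. In particular $w$ extends smoothly to $t=0$ over $\Gamma\setminus K$, and $w\in\cO^\infty$.
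\end{proof}

\section{Selection of the domain}\label{sec:selection}
From now on $v=V+w\in\cO^1$, $R=re^v=e^u$ and $F=\log\rho-u$. The hypersurfaces $\{\rho=R,\ \theta\in J\}$ move by mean curvature in Euclidean space, and
\begin{equation}\label{eq:almost-Neumann}
 u_\theta=w_\theta\in\cO^\infty\qquad\text{at }\theta=0,\pi.
\end{equation}
Let $\overline\nabla$ denote the Euclidean gradient. Since $p\in\cO^1$, the proof of Lemma~\ref{lem:graph} shows that on the tube $\{\rho=R\}$ the vector $R\overline\nabla F$ equals $\partial_\rho$ plus a vector whose components in the frame used there lie in $\cO^1$. It also shows that $R^2|\operatorname{Hess}_gF|\leq C$. Moreover $r^2u_t+1\in\cO^1$. For small $T$ the tube therefore moves strictly inward, and over $J$ we have
\begin{equation}\label{eq:curvature}
 H=\frac{-u_t}{|\overline\nabla F|}\geq\frac1{2r},\qquad |A|\leq\frac Cr.
\end{equation}

The normal velocity of the tube is $u_t\overline\nabla F/|\overline\nabla F|^2$. In the parameters $(z,\theta)$, its trajectories solve
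\begin{equation}\label{eq:trajectories}
 \dot z=Z(z,\theta,t),\qquad\dot\theta=\Theta(z,\theta,t),\qquad\text{where }Z\in\cO^0,\quad\Theta\in\cO^{-1}.
\end{equation}
At $\theta=0,\pi$ we have $d\theta=dy_2/y_1$ and $dy_2(\overline\nabla F)=\partial_{y_2}F=-u_\theta/y_1$. Thus \eqref{eq:almost-Neumann} gives
\begin{equation}\label{eq:Theta}
 \Theta=-\frac{u_tu_\theta}{R^2|\overline\nabla F|^2}\in\cO^\infty\qquad\text{at }\theta=0,\pi.
\end{equation}

\begin{lemma}\label{lem:trajectories}
Let $\theta_0\in\{0,\pi\}$. For all sufficiently small $T$ there is a function $f_{\theta_0}\in\cO^\infty$ on $\cX$ such that the set $\{\theta=\theta_0+f_{\theta_0}(z,t)\}$ is a union of trajectories of \eqref{eq:trajectories}.
\end{lemma}
\begin{proof}
Each derivative of $(Z,\Theta)$ with respect to $(z,\theta)$ is bounded by $Cr^{-3/2}\leq C|t|^{-3/4}$, which is integrable in time. Hence \eqref{eq:trajectories} can be solved backward from $t=0$. This gives diffeomorphisms $\Psi_t$ of $\Gamma\times\Sc$, $-T\leq t\leq0$, with $\Psi_0=\mathrm{id}$, whose $C^k$ distance from the identity is at most $C_kT^{1/4}$. For small $T$, the image $\Psi_t(\Gamma\times\{\theta_0\})$ is a graph $\theta=\theta_0+f(z,t)$, and all $z$-derivatives of $f$ are uniformly bounded. On $\cX$ the function $f$ solves
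\[
 f_t+Z(z,\theta_0+f,t)\cdot\nabla f=\Theta(z,\theta_0+f,t).
\]
It is therefore smooth on $\cX$, and each of its derivatives is bounded by a constant times a power of $1/r$.

Along a trajectory, $\frac{d}{dt}r^2=2(\nabla W\cdot Z-1)<0$, since $\nabla W\cdot Z\in\cO^2$. Along a trajectory with $\theta(0)=\theta_0$, \eqref{eq:Theta} gives
\[
 |\dot\theta|\leq C_Nr^N+C|t|^{-3/4}|\theta-\theta_0|.
\]
Apply Gronwall's inequality backward from time $0$ to time $t$. As $r$ is largest at time $t$, we obtain $|f|\leq C_Nr^N$ for every $N$. Now \eqref{eq:criterion} shows that $f\in\cO^\infty$.
\end{proof}

Define
\begin{equation}\label{eq:M}
 M_t=\{\rho=R(z,\theta,t):\ z\in\Gamma,\ f_0(z,t)\leq\theta\leq\pi+f_\pi(z,t)\},\qquad -T\leq t<0.
\end{equation}
For small $T$ these angles lie in the interior of $J$, so $M_t$ is a mean curvature flow.

\begin{lemma}\label{lem:barrier}
There is $\sigma\in C^\infty(\partial\Omega_0)$, supported in $\{|y_1|\leq3\sqrt T\}$, whose graph $\{y_2=\sigma(z,y_1)\}$ contains $\partial M_t$ for $-T\leq t<0$. Its derivatives of order $k\geq0$ are bounded by $C_{k,N}|y_1|^N$ for every $N$.
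\end{lemma}
\begin{proof}
We construct $\sigma$ for $y_1>0$ from $f=f_0$. The construction for $y_1<0$ from $f_\pi$ is the same. The boundary component $\theta=f$ is given by
\[
 y_1=Y(z,t):=R(z,f,t)\cos f,\qquad y_2=R(z,f,t)\sin f.
\]
We have $Y/r-1\in\cO^1$, and the second function lies in $\cO^\infty$. In particular $Y/r$ and $-rY_t$ are as close to one as we wish when $T$ is small. Put $Y(z,0)=0$ for $z\in K$, so that $Y(\cdot,0)$ is continuous. The map $(z,t)\mapsto(z,Y(z,t))$ is then a diffeomorphism from $\cX$ onto
\[
 S=\{(z,y_1):\ y_1>0,\ Y(z,0)\leq y_1\leq Y(z,-T)\}.
\]
Each derivative of its inverse is bounded by a constant times a power of $1/y_1$. Hence the formula $\sigma(z,Y)=R\sin f$ defines a smooth function on $S$ that satisfies the stated bounds.

It remains to extend $\sigma$ across the two edges of $S$. For $z\notin K$, the inequality $W\leq T$ gives $r(z,-T)\geq\sqrt2\,r(z,0)$. Thus $Y(z,-T)\geq e^{1/4}Y(z,0)$ for all $z$ if $T$ is small. Over $\Gamma\setminus K$, replace $y_1$ by $\eta=\log(y_1/Y(z,0))$. For $|\eta|\leq\frac14$, each derivative of this change of variables and of its inverse is bounded by a constant times a power of $1/y_1$. The function $\sigma$ is defined for $0\leq\eta\leq\frac14$, and all its derivatives in $(z,\eta)$ are $O(Y(z,0)^N)$ there for every $N$. Apply the extension operator of Seeley \cite{Seeley} in the variable $\eta$, followed by a fixed cutoff that vanishes for $\eta\leq-\frac18$. This operator is linear, is bounded in each $C^k$ norm, and commutes with derivatives in $z$. The extension therefore satisfies the same bounds. In the same way, using $\log(y_1/Y(z,-T))$, we extend $\sigma$ across the outer edge so that it vanishes for $y_1\geq e^{1/8}Y(z,-T)$. Since $r\leq2\sqrt T$, the last quantity is less than $3\sqrt T$.

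Set $\sigma=0$ at all remaining points. If $z\in K$ and $y_1>0$, a neighborhood of $(z,y_1)$ misses the inner extension, because $Y(\cdot,0)$ is continuous and vanishes at $z$. Thus $\sigma$ is smooth for $y_1\neq0$. All its derivatives are $O(|y_1|^N)$, so it is smooth across $\Gamma=\{y_1=0\}$ as well.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Let $\sigma$ be given by Lemma~\ref{lem:barrier}. The bounds and the support condition in that lemma imply (i). Let $\Omega$ be the domain that equals $\{y_2>\sigma(z,y_1)\}$ in our coordinate neighborhood of $\Gamma$ and equals $\Omega_0$ outside it.

Fix $(z,t)\in\cX$. For small $T$, the function
\[
 \theta\longmapsto r^{-1}\bigl(R\sin\theta-\sigma(z,R\cos\theta)\bigr)
\]
is $C^1$-close to $\sin\theta$ on $\Sc$, uniformly in $(z,t)$. It thus has exactly two zeros. By Lemma~\ref{lem:barrier} and continuity these are $f_0$ and $\pi+f_\pi$, and the function is positive between them. Hence $M_t\subset\overline\Omega$ and $M_t\cap\partial\Omega=\partial M_t$. Moreover, $M_t$ is the relative boundary in $\overline\Omega$ of the compact region
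\begin{equation}\label{eq:U}
 U_t=\overline\Omega\cap\{\rho\leq R(z,\theta,t)\}.
\end{equation}

By Lemma~\ref{lem:trajectories}, the normal trajectory through a point of $\partial M_t$ remains in the boundary of the evolving hypersurface, and hence in $\partial\Omega$. Its velocity $\vec H$ is therefore tangent to $\partial\Omega$. Since $\vec H\neq0$ by \eqref{eq:curvature}, the hypersurface $M_t$ meets $\partial\Omega$ orthogonally. Thus $M_t$ is a free boundary mean curvature flow in $\Omega$. Property (ii) follows from \eqref{eq:curvature} and \eqref{eq:M}.

By \eqref{eq:curvature}, $|A|$ is comparable to $1/r$. The curvature tends to infinity along a sequence of points with parameters $(z_i,\theta_i,t_i)$ exactly when $t_i\to0$ and $W(z_i)\to0$. In that case $R\to0$, so the points accumulate only on $K$. Conversely, for $z\in K$ the cross-section over $z$ converges to the point $z$, and its curvature tends to infinity. After translating time by $T$, this proves (iii).

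The curvature bound in (iv) follows from $r^2\geq2|t|$. Let $z_0\in K$, and rescale the flow parabolically about $(z_0,0)$. Since $W$ vanishes to infinite order at $z_0$, the rescalings of $r$ converge locally smoothly to $\sqrt{-2t}$ for $t<0$. The functions $v$, $f_0$ and $f_\pi$ tend to zero together with their rescaled derivatives, and the rescaled coordinates converge to orthonormal linear coordinates. The rescaled flows therefore converge smoothly to the half-cylinder $\{|y|=\sqrt{-2t},\ y_2\geq0\}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose a unit normal field $\mathbf n$ along $\Gamma\subset\R^3$ and a small $\varepsilon>0$. In the normal plane at each $z\in\Gamma$, take the open disc of radius $\varepsilon$ centered at $z+\varepsilon\mathbf n(z)$. The union of these discs is a smooth solid torus $\Omega_0$, and $\Gamma$ is a two-sided curve on its boundary. Theorem~\ref{thm:general} applies to $\Omega_0$, $\Gamma$ and $K$. Since $\sigma=0$ on $\Gamma$, we have $\Gamma\subset\partial\Omega$.
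\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:times}]
Let $\Omega_0$ be the unit ball and $\Gamma$ an equator of its boundary. Choose $K$ so that $\Gamma\setminus K$ has infinitely many components $\Gamma_1,\Gamma_2,\ldots$. For small $T$, the domain $\Omega$ of Theorem~\ref{thm:general} is strictly convex and as close to the ball as we wish. We keep the first singular time at $0$, and continue the regions \eqref{eq:U} by the level set flow.

The spacetime track is closed and the regions are nested, so $U_0=\bigcap_{t<0}U_t$. Its cross-section over $z\in K$ is the single point $z$. Over $z\notin K$ it is given by \eqref{eq:U} with $R(z,\theta,0)>0$. The relative interior of $U_0$ is thus the disjoint union of nonempty relatively open sets $P_i$ lying over the $\Gamma_i$. Each $P_i$ contains a ball, so
\[
 t_i=\sup\{t:\ U_t\cap P_i\neq\emptyset\}>0.
\]
For every $t>0$, the compact set $U_t$ is contained in $\bigcup_iP_i$, and so it meets only finitely many $P_i$. Hence $t_i\to0$, and the $t_i$ take infinitely many finite values.

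For $t>0$ the sets $U_t\cap P_i$ are compact and nested. If $t_i$ is finite, it follows that $U_{t_i}\cap P_i$ is nonempty. This set contains no ball, since otherwise the flow would meet $P_i$ after time $t_i$. Thus $U_{t_i}$ is not a smooth region, and $t_i$ is a singular time.
\end{proof}

\end{document}
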